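\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cN}{\mathcal N}\newcommand{\cB}{\mathcal B}
\newcommand{\bG}{\mathbf G}\newcommand{\fp}{\mathfrak p}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Positive density for Kleinian group orbits]{A positive density theorem for heights of Kleinian group orbits and for all integral Kleinian circle packings}
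\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a subgroup of a Bianchi group has critical exponent greater than $1$ and contains a Fuchsian lattice, then the heights of its orbit in $\mathbb H^3$ have positive density in the integers. The group need not have cusps, and its exponent may be arbitrarily close to $1$. The same argument extends the positive density theorem of Bourgain and Fuchs from Apollonian gaskets to every integral Kleinian circle packing, including those in which no two circles touch.
\end{abstract}

\keywords{thin group, Bianchi group, circle packing, positive density, sieve}
\maketitle

\section{Introduction}

The affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS} finds almost primes among the values of a polynomial on the orbit of a thin group. A finer problem is to decide how many integers occur as values. For the curvatures of an integral Apollonian gasket, Bourgain and Fuchs \cite{BF1} proved positive density, and Bourgain and Kontorovich \cite{BK1} proved that almost every admissible integer occurs. Other packings are treated in \cite{Zh,FSZ}, and thin groups and semigroups in $\SL_2(\Z)$ in \cite{BK0,BK2}. Each of these works needs either unipotent elements, which give polynomial families of values, or a critical exponent near the largest possible. This paper treats groups that may have neither.

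Let $K$ be an imaginary quadratic field with ring of integers $\cO$, and let $\Gamma<\SL_2(\cO)$ have critical exponent $\delta(\Gamma)$. If $\gamma\in\Gamma$ has bottom row $(c,d)$, then $\gamma$ moves the point $\mathbf j\in\mathbb H^3$ to height $1/H(\gamma)$, where
\[
H(\gamma)=|c|^2+|d|^2\in\Z .
\]
Call a positive integer \emph{admissible} if it is congruent to an element of $H(\Gamma)$ to every modulus. Xiao and Zhang \cite{XZ} made the following conjecture.

\begin{conjecture*}
If $\Gamma$ is geometrically finite and $\delta(\Gamma)>1$, then all but finitely many admissible integers lie in $H(\Gamma)$.
\end{conjecture*}

They proved that almost all admissible integers lie in $H(\Gamma)$ when $\Gamma$ has a rank two cusp and $\delta(\Gamma)$ is very close to $2$. In related problems, reciprocity laws create infinitely many exceptions, of density zero \cite{HKRS,RS}. This leaves intact the prediction that $\delta(\Gamma)=1$ is the threshold for positive density.

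We confirm that prediction for every group that contains a \emph{Fuchsian lattice}, that is, a subgroup that preserves a round disc and acts on it with finite covolume.

\begin{theorem}\label{heights}
Let $\Gamma<\SL_2(\cO)$ contain a Fuchsian lattice, and suppose that $\delta(\Gamma)>1$. Then
\[
\#\big(H(\Gamma)\cap[1,N]\big)\gg N
\]
for all large $N$. The same holds inside every residue class that meets $H(\Gamma)$.
\end{theorem}

Following Kapovich and Kontorovich \cite{KK}, a \emph{Kleinian circle packing} is an infinite family of round discs, with disjoint interiors and dense union, whose set of limit points is the limit set of a geometrically finite group. It is \emph{integral} if all its curvatures are integers. This class includes the crystallographic packings of \cite{KN}.

\begin{theorem}\label{packings}
Every integral Kleinian circle packing has $\gg N$ distinct curvatures in $[1,N]$, for all large $N$.
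\end{theorem}

Both results follow from our main theorem. We regard a Hermitian matrix $\Phi$ as the form $\Phi(z)=z\Phi z^*$ on row vectors, and we call $z\in\cO^2$ \emph{unimodular} if its entries generate $\cO$.

\begin{theorem}\label{main}
Let $\Gamma<\SL_2(\cO)$ contain a Fuchsian lattice and preserve no circle. Let $\Phi$ be a nonsingular $2\times2$ Hermitian matrix over $\cO$, and let $\xi\in\cO^2$ be unimodular. Then, for all large $N$,
\[
\#\big(\{\Phi(\xi\gamma):\gamma\in\Gamma\}\cap[-N,N]\big)\gg N .
\]
\end{theorem}

\begin{remark}
The condition $\delta(\Gamma)>1$ cannot be dropped: the heights of a cocompact Fuchsian lattice have density zero (Remark \ref{zero}). On the other hand, take the free product of a torsion-free cocompact Fuchsian lattice in $\SL_2(\cO)$ with a high power of a suitable loxodromic element. This group is convex cocompact, Theorem \ref{heights} applies to it, and its exponent tends to $1$ as the power grows.
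\end{remark}

\begin{remark}
The closest earlier result on packings is the density one theorem of Fuchs, Stange and Zhang \cite{FSZ}. It requires a congruence subgroup of $\mathrm{PSL}_2(\Z)$ and a tangency, which together give Sarnak's shifted binary quadratic forms \cite{Sa}. That paper records Oh's question of how general the methods of \cite{BF1,BK1} are, and it leaves non-congruence stabilizers as an open problem. There are also integral packings with no tangencies at all \cite{KK}. Theorem \ref{packings} covers both situations. For cocompact stabilizers, we know of no earlier positive density result.
\end{remark}

\begin{remark}
Our replacement for the binary forms is the following. A value $n$ on a Fuchsian suborbit makes a quadratic polynomial $F(n,a)$ the norm of an element of $\cO$ in a prescribed class modulo an integer $a$. We take $a$ near $(\log N)^{\log2}$. At this scale, conjugating small prime factors of the element spreads it over the possible classes. This lets us discard the class condition at the cost of only a constant factor, after which an upper bound sieve controls the overlaps between different $a$.

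The use of a second moment over polylogarithmically many suborbits comes from \cite{BF1}. The scale $(\log N)^{\log 2}$ and subset products in class groups appear in work on binary forms by Blomer--Granville \cite{BG}, Bourgain--Fuchs \cite{BF2} and Green--Soundararajan \cite{GS}.
\end{remark}

\begin{remark}
We do not prove density one. The sieve loses a constant factor at the large prime factors of $F(n,a)$. To remove this loss within our method, one would need asymptotics for the correlation between two quadratic polynomials being norms from $K$.
\end{remark}

\section{Setup of the Problem and The Second Moment Method}

\subsection{Setup of the problem}\label{setup}

Let $\Gamma,\Phi,\xi$ be as in Theorem \ref{main}. Implied constants may depend on these and on the choices made in this subsection. We write $\Gamma(q)$ for the kernel of reduction modulo $q$ in $\Gamma$.

Let $\cV$ be the real space of $2\times2$ Hermitian matrices, and let $\cV(\Z)$ and $\cV(\Q)$ consist of those with entries in $\cO$ and in $K$. The group $\SL_2(\C)$ acts by $M\cdot\Psi=M\Psi M^*$, so that $(M\cdot\Psi)(z)=\Psi(zM)$. It preserves the pairing
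\[
\langle\Psi,\Psi'\rangle=\det(\Psi+\Psi')-\det\Psi-\det\Psi'.
\]
If $M\in\SL_2(\C)$ has first row $z$, then $\Psi(z)=\langle\Psi,\Pi_z\rangle$, where $\Pi_z=M^{-1}\cdot\operatorname{diag}(0,1)$ is a nonzero singular form vanishing at $z$. We let matrices act on the right on the sphere $\mathbb P^1(\C)$ of lines $[z]$.

Let $\Gamma_1<\Gamma$ be a Fuchsian lattice, with boundary circle $C$. The $\Gamma_1$-invariant forms make up a line in $\cV$, which is defined over $\Q$. So $C=\{[z]:h(z)=0\}$ for a $\Gamma_1$-invariant $h\in\cV(\Z)$ with $\det h<0$. Put $\bG=\operatorname{SU}(h)$, a $\Q$-form of $\SL_2$, and
\[
\Lambda=\bG(\Z)=\{M\in\SL_2(\cO):M\cdot h=h\}.
\]
The group $\Gamma_1$ has finite index in $\Lambda$. Choose complex coordinates in which $h=|z_1|^2-|z_2|^2$, put $|z|^2=|z_1|^2+|z_2|^2$, and let $\|\cdot\|$ be the operator norm. For $\gamma\in\Lambda$, the number $\log\|\gamma\|^2$ is the hyperbolic distance by which $\gamma$ moves the centre of the disc.

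For $\Psi\in\cV(\Z)$ put $\rho_\Psi=\langle h,\Psi\rangle$ and
\begin{equation}\label{defF}
F_\Psi(n,a)=-\det(a\Psi-nh)=-n^2\det h+\rho_\Psi an-a^2\det\Psi .
\end{equation}
This binary form has discriminant $D_\Psi=\rho_\Psi^2-4\det h\det\Psi$. We call $\Psi$ \emph{generic} if $\rho_\Psi\ne0$ and $D_\Psi$ is a positive nonsquare. A nonsingular $\Psi$ is generic once $|\rho_\Psi|$ is large in terms of $\det h\det\Psi$.

The limit set of $\Gamma$ contains infinitely many translates of $C$. Otherwise a subgroup of finite index would preserve $C$, the limit set would equal $C$, and $\Gamma$ would preserve it. Pairs of loxodromic fixed points are dense in the square of the limit set. Hence there is a loxodromic $g\in\Gamma$ with eigenvectors $e_+,e_-$ at which neither $h$ nor $\Phi$ vanishes. Say $e_+g=\lambda e_+$ with $|\lambda|>1$.

For $\Psi\in\{h,\Phi\}$, the forms $|\lambda|^{-2m}g^m\cdot\Psi$ converge to a nonzero multiple of $\Pi_{e_-}$, and $\langle h,\Pi_{e_-}\rangle=h(e_-)\neq0$. So $g^m\cdot\Psi$ is generic for large $m$. Replacing $\Phi$ by $g^m\cdot\Phi$ does not change the set of values, so we assume that $\Phi$ is generic. Write
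\[
F=F_\Phi,\qquad E=\Q(\sqrt{D_\Phi}),
\]
and let $\chi_K,\chi_E$ be the quadratic characters of $K$ and $E$. These are distinct, since $E$ is real.

Choose disjoint closed discs $U,U_-$ around $[e_+],[e_-]$ that miss $C$. Let $g_0$ be a positive power of $g$ that maps the complement of $U_-$ into $U$ and makes $h'=g_0\cdot h$ generic. Replacing $\xi$ by a $\Gamma$-translate, we assume that $[\xi]\in U$. Since $U$ is compact and misses $C$, the explicit form of matrices in $\operatorname{SU}(1,1)$ gives
\begin{equation}\label{size}
|h(z)|\asymp|z|^2,\qquad |z\gamma|\asymp|z|\,\|\gamma\|\qquad([z]\in U,\ \gamma\in\Lambda).
\end{equation}
As $\Lambda$ acts properly discontinuously off $C$, the set
\[
\Theta=\{\gamma\in\Lambda:(U\cup U_-)\gamma\cap(U\cup U_-)\neq\emptyset\}
\]
is finite. Put $a_*=h(\xi g_0)$, $n_*=\Phi(\xi g_0)$ and $F_*=F(n_*,a_*)$. Then $a_*\neq0$ by \eqref{size}, and $F_*\neq0$ because $F$ is irreducible.

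Finally, let $q=q_1^2$ and $\Delta=\Gamma_1\cap\Gamma(q)$, where $q_1$ is a multiple of
\[
210\,\operatorname{disc}(K)\,\det h\,\det\Phi\,D_\Phi D_{h'}\,a_*F_*.
\]
The group $\Delta$ is torsion-free. We take $q_1$ so divisible that $\Delta\cap\Theta=\{1\}$, and that $\Delta$ surjects onto $\bG(\Z/d\Z)$ for every squarefree $d$ coprime to $q$. The latter is possible because the closure of $\Gamma_1$ in $\prod_p\bG(\Z_p)$ is open, by strong approximation \cite[Theorem 7.12]{PR}. Put
\[
\Delta[X]=\{\gamma\in\Delta:X<\|\gamma\|^2\le2X\}.
\]

\subsection{The second moment method}

Let $\kappa$, $s$ and $\eta$ be the constants in Lemmas \ref{count}, \ref{sieve} and \ref{thin} below, and put
\[
\sigma=\frac{\eta}{30},\qquad\theta=\frac{\kappa}{10s+10}.
\]
Let $N$ be large, and set
\[
L=\log N,\qquad y_0=\exp(L^{\sigma^2}),\qquad y_1=\exp(L^{1-\sigma^2}),\qquad y=N^\theta.
\]
Let $\mathscr P$ be the set of primes in $(y_0,y_1]$ that split in both $K$ and $E$. Define
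\begin{equation}\label{Sigma}
\Sigma=\sum_{p\in\mathscr P}\frac4p=(1-2\sigma^2)\log L+O(1),\qquad A=2^\Sigma .
\end{equation}
Thus $A\le L$. In Section \ref{ens} we construct the following ensemble.

\begin{proposition}\label{ensemble}
There is a finite set $\cZ\subset\xi\Gamma$ with the following properties, where $\cZ_a=\{z\in\cZ:h(z)=a\}$ and $m_a=|\cZ_a|$.
\begin{enumerate}
\item[(a)] Every $z\in\cZ$ satisfies $z\equiv\xi g_0\pmod q$, $[z]\in U$, $|z|^2\asymp A$ and $\sum_{p\mid h(z),\,p\nmid q}1/p\ll1$.
\item[(b)] $|\cZ|\gg A^{1+\eta\sigma}$, and $m_a\le A^{3\sigma}$ for every $a$.
\item[(c)] If $d\le A^{\kappa/8}$ is squarefree and coprime to $q$, then for every $r$,
\[
\sum_{a\equiv r\ (\mathrm{mod}\ d)}m_a\ll\frac{3^{\omega(d)}}{d}|\cZ|.
\]
\end{enumerate}
\end{proposition}

From now on $a$ and $a'$ range over the values of $h$ on $\cZ$, so that $|a|\asymp A$. Let $k_a$ be the least integer with
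\begin{equation}\label{defk}
2^{k_a}m_a\ge A\log A,\qquad\text{and put}\qquad \nu_a=\frac{(\Sigma/2)^{k_a}}{k_a!\,L}.
\end{equation}
By (b), $|k_a-\Sigma|\le3\sigma\Sigma$. For $k\geq1$, the inequalities $k!\le e\sqrt k\,(k/e)^k$ and $\log t\le t-1$ give
\[
\frac{\Sigma^k}{k!}\ge\frac1{e\sqrt k}\exp\Big(\Sigma-\frac{(k-\Sigma)^2}{\Sigma}\Big).
\]
Also $Le^{-\Sigma}\ll e^{3\sigma^2\Sigma}$ by \eqref{Sigma}, and $2^{k_a}m_a<2A\log A$. Hence
\begin{equation}\label{stirling}
\frac{m_a}{\nu_a}\ll A\,\Sigma^{3/2}e^{12\sigma^2\Sigma}.
\end{equation}
In particular, $\nu_a\gg1/L$.

Let $\mathscr D_a$ be the set of products of $k_a$ distinct primes from $\mathscr P$. Each $d\in\mathscr D_a$ satisfies $d\le y_1^{k_a}\le y$ and $\sum_{p\mid d}1/p\le1$. Let $\cN_a(d)$ be the set of integers $|n|\le N$ such that the primes $p\le y$, $p\nmid q$, dividing $F(n,a)$ are exactly the primes dividing $d$. Put
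\[
\cN_a=\bigcup_{d\in\mathscr D_a}\cN_a(d),\qquad
\mathcal R_a=\cN_a\cap\{\Phi(z\gamma):z\in\cZ_a,\ \gamma\in\Delta\}.
\]
Our counting function is
\begin{equation}\label{defR}
R(n)=\frac1{|\cZ|}\sum_a\frac{m_a}{\nu_a}\,\mathbf 1\{n\in\mathcal R_a\}.
\end{equation}
If $R(n)>0$, then $n$ is one of the integers counted in Theorem \ref{main}. We show that $\sum R(n)\gg N$ in Section \ref{first}, and that $\sum R(n)^2\ll N$ in Section \ref{second}.

\section{Some Lemmas}

For each unimodular $z$, fix $M_z\in\SL_2(\cO)$ with first row $z$, and let $b_z$ be the upper right entry of $M_z\cdot h$. The upper left entry is $h(z)$, so
\begin{equation}\label{bz}
|b_z|^2\equiv-\det h\pmod{h(z)}.
\end{equation}

\begin{lemma}\label{norm}
Let $z$ be unimodular with $a=h(z)\neq0$. Let $\Psi\in\cV(\Z)$, $\gamma\in\Lambda$ and $n=\Psi(z\gamma)$. Let $\alpha\in\cO$ be the upper right entry of $M_z\cdot\big(a(\gamma\cdot\Psi)-nh\big)$. Then
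\[
|\alpha|^2=F_\Psi(n,a),\qquad\alpha\equiv-nb_z\pmod a .
\]
If $\Psi$ is generic, then $z$, $n$ and $\alpha$ determine $\gamma$ up to $O_\Psi(1)$ possibilities.
\end{lemma}

\begin{proof}
Put $x=\gamma\cdot\Psi$. The upper left entry of $M_z\cdot(ax-nh)$ is $an-na=0$, so its determinant is $-|\alpha|^2$. Since $ax-nh=\gamma\cdot(a\Psi-nh)$, the determinant is also $-F_\Psi(n,a)$. The congruence is immediate.

The numbers $n$ and $\alpha$ determine the first row of $M_z\cdot x$. The equation $\langle h,x\rangle=\rho_\Psi$ then determines the lower right entry, which occurs in it with coefficient $a$. So $x$ is determined, and it remains to show that the stabilizer of $\Psi$ in $\Lambda$ is finite. Since $D_\Psi>0$, the real pencil spanned by $h$ and $\Psi$ contains two independent singular forms $\pm|\varphi_1|^2$ and $\pm|\varphi_2|^2$, with $\varphi_1,\varphi_2$ linear. The stabilizer is discrete and preserves the definite form $|\varphi_1|^2+|\varphi_2|^2$.
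\end{proof}

\begin{remark}\label{zero}
If $\Gamma_1$ is cocompact, then $h$ is anisotropic over $K$. Apply Lemma \ref{norm} with $z=(0,1)$ and $\Psi$ the identity matrix $I$. It shows that $F_I(n,h(z))$ is a norm from $K$ for every $n\in H(\Gamma_1)$. Since $D_I>0$, a positive proportion of the primes $p$ are inert in $K$ and give this polynomial two simple roots modulo $p$. Each such prime excludes $2p-2$ classes of $n$ modulo $p^2$. So $H(\Gamma_1)$ has density zero.
\end{remark}

\begin{lemma}\label{local}
Let $p\nmid q$, let $z$ be unimodular with $h(z)=a$, and let $\gamma$ be uniformly distributed in $\bG(\F_p)$.
\begin{enumerate}
\item[(i)] For $\Psi\in\{\Phi,h'\}$, the value $\Psi(z\gamma)$ takes each residue with probability at most $2/(p-1)$.
\item[(ii)] Let $\beta_z(p)$ be the probability that $F(\Phi(z\gamma),a)\equiv0\pmod p$. Then $\beta_z(p)\le4/(p-1)$, and for $p\nmid a$,
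\[
\beta_z(p)=\frac{(1+\chi_K(p))(1+\chi_E(p))}{p}+O(p^{-2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the quadric
\[
\mathcal Q=\{x\in\cV(\Z)/p\cV(\Z):\ \langle h,x\rangle=\rho_\Psi,\ \det x=\det\Psi\}.
\]
Subtracting a fixed multiple of $h$ identifies $\mathcal Q$ with the level set $\det=-D_\Psi/(4\det h)\neq0$ in the nondegenerate ternary space $h^\perp$. Hence $|\mathcal Q|=p^2\pm p$. Over $\overline\F_p$, the action of $\bG$ on $h^\perp$ is the adjoint representation, and this level set is a single orbit whose stabilizers are tori. By Lang's theorem, $\bG(\F_p)$ is transitive on $\mathcal Q$. So $x=\gamma\cdot\Psi$ is uniformly distributed on $\mathcal Q$.

Modulo $p$, the form $\Pi_z$ is nonzero and singular, so it is not a multiple of $h$. The condition $x(z)=r$ therefore cuts $\mathcal Q$ by a plane, and such a section has at most $2p$ points. This proves (i). The first claim in (ii) follows, since $F(\cdot,a)$ has at most two roots.

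Suppose that $p\nmid a$. The computation in Lemma \ref{norm} is then reversible modulo $p$. It gives a bijection between $\mathcal Q$ and the pairs $(n,\alpha)\in\F_p\times\cO/p\cO$ with $\alpha\bar\alpha=F(n,a)$. A nonzero residue is the norm of $p-\chi_K(p)$ elements, and zero is the norm of $p+\chi_K(p)(p-1)$ elements. Since $F(\cdot,a)$ has $1+\chi_E(p)$ roots,
\[
\beta_z(p)=(1+\chi_E(p))\,\frac{p+\chi_K(p)(p-1)}{p^2+\chi_K(p)\chi_E(p)p}.\qedhere
\]
\end{proof}

The next three lemmas are standard tools.

\begin{lemma}\label{count}
There are $c_1>0$ and $0<\kappa\le1$ such that, for all $X\ge1$, all squarefree $d$ coprime to $q$ and all $\Omega\subset\bG(\Z/d\Z)$,
\[
\#\{\gamma\in\Delta[X]:\gamma\bmod d\in\Omega\}=c_1X\frac{|\Omega|}{|\bG(\Z/d\Z)|}+O(d^3X^{1-\kappa}).
\]
\end{lemma}

\begin{proof}
The group $\Delta$ is finitely generated and has semisimple Zariski closure. By the theorem of Salehi Golsefidy and Varj\'u \cite[Theorem 1]{SGV}, its Cayley graphs modulo squarefree $d$ form a family of expanders. Let $Y_d$ be the corresponding cover of $\Delta\backslash\mathbb H^2$. By the Brooks--Burger comparison (\cite{Br}, and \cite{EHK} for surfaces with cusps), the Laplacians of the $Y_d$ have a uniform spectral gap. So averaging over balls of radius $r$ has norm $O(e^{-\kappa_0r})$ on the functions of mean zero in $L^2(Y_d)$, for some $0<\kappa_0\le1/2$ independent of $d$.

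Test this operator against the normalized indicator functions of $\epsilon$-balls around two points of $Y_d$ above the centre of the disc. Their $L^2$ norms are $O(1/\epsilon)$. It follows that the number of $\gamma\in\Delta$ in a given class modulo $d$ with $\|\gamma\|^2\le e^r$ is
\[
\frac{\pi e^r}{\operatorname{vol}Y_d}+O\big(\epsilon e^r+\epsilon^{-2}e^{(1-\kappa_0)r}\big).
\]
Take $\epsilon\asymp e^{-\kappa_0r/3}$, subtract the counts for two radii, and sum over the at most $d^3$ classes in $\Omega$.
\end{proof}

\begin{lemma}[Fundamental lemma of the sieve, {\cite[Lemma 6.3]{IK}}]\label{sieve}
There is an absolute constant $s\ge1$ with the following property. Let $\mathscr Q$ be a set of primes $p\le y$, and let $\beta$ be multiplicative with $0\le\beta(p)\le\min(1/2,5/p)$ on $\mathscr Q$. Let $\mathscr X$ be a finite set with subsets $\mathscr X_p$, $p\in\mathscr Q$, and let $Y>0$. For squarefree $l$ composed of primes in $\mathscr Q$, write
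\[
\#\{x\in\mathscr X:x\in\mathscr X_p\text{ for all }p\mid l\}=Y\beta(l)+r_l .
\]
Then the number of elements of $\mathscr X$ in no $\mathscr X_p$ lies between $\frac12YV-\mathcal E$ and $2YV+\mathcal E$, where $V=\prod_{p\in\mathscr Q}(1-\beta(p))$ and $\mathcal E=\sum_{l\le y^s}|r_l|$.
\end{lemma}

In our applications $p\ge11$ and $\beta(p)\le4/(p-1)$, so the hypothesis on $\beta$ holds.

\begin{lemma}[Siegel--Walfisz theorem for $K$, \cite{Mi}]\label{SW}
For every $B>0$ there is $c>0$ such that
\[
\sum_{\Nm\fp\le t}\psi(\fp)\ll_B t\exp(-c\sqrt{\log t})
\]
for every nonprincipal ray class character $\psi$ of $K$ whose modulus has norm at most $(\log t)^B$.
\end{lemma}

The last lemma is of the type studied by Erd\H os and R\'enyi \cite{ER}. Its proof uses a squaring argument from the theory of covering codes \cite{DP}.

\begin{lemma}\label{subset}
Let $G$ be a finite abelian group, $J\le G$ a subgroup and $\cB\subset G$ a subset. Let $u_1,\dots,u_k$ be independent and uniformly distributed in $J$, and put $u_I=\prod_{i\in I}u_i$. Then
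\[
\mathbb E\max_{t\in G}\#\{I\subset\{1,\dots,k\}:u_I\in t\cB\}\le\frac{2^{k+1}|\cB|}{|J|}+\log|J| .
\]
\end{lemma}

\begin{proof}
Translate the part of $\cB$ in each coset of $J$ into $J$, and let $\cB'$ be the union of these translates. Then $|\cB'|\le|\cB|$, and each set $t\cB\cap J$ lies in a $J$-translate of $\cB'$. So we may assume that $G=J$.

Put $f_j(t)=\#\{I\subset\{1,\dots,j\}:tu_I\in\cB\}$ and $W_j=|J|^{-1}\sum_te^{f_j(t)}$. We have $f_j(t)=f_{j-1}(t)+f_{j-1}(tu_j)$, so the average of $W_j$ over $u_j$ is $W_{j-1}^2$. By Jensen's inequality, $\mathbb E\log W_j\le2\,\mathbb E\log W_{j-1}$. Finally,
\[
\log W_0\le(e-1)\frac{|\cB|}{|J|},\qquad\max_tf_k(t)\le\log W_k+\log|J|.\qedhere
\]
\end{proof}

\section{Construction of the Ensemble}\label{ens}

We first show that the orbit grows faster than that of a Fuchsian lattice. The argument is the usual one for a gap between critical exponents; compare \cite{DOP}. Since $\Delta\cap\Theta=\{1\}$,
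\begin{equation}\label{pingpong}
\text{the sets $U\gamma$, $\gamma\in\Delta$, are pairwise disjoint and miss $U_-$.}
\end{equation}

\begin{lemma}\label{thin}
There is $0<\eta\le1$ such that for every large $T$ there is a set $\mathcal S\subset\xi\Gamma(q)$ with $T^{1+\eta}\ll|\mathcal S|\ll T^2$, whose elements $v$ satisfy $|v|^2\le T$ and give distinct points $[v]\in U$.
\end{lemma}

\begin{proof}
Let $g_1$ be a positive power of $g_0$ that lies in $\Gamma(q)$. By \eqref{pingpong}, the \emph{letters} $\gamma g_1$, $\gamma\in\Delta$, map $U$ onto pairwise disjoint subsets of $U$. Give the letter $\gamma g_1$ the weight $w=2\|\gamma\|^2\|g_1\|^2\geq2$, and give a word the product of the weights of its letters. By Lemma \ref{count} with $d=1$, the sum of $1/w$ over all letters diverges. So there are a finite set of letters and $0<\eta\le1$ with $\sum w^{-1-\eta}\ge1$. Let $w_0$ be the largest weight in this set.

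Build words from this set by adding letters on the left, and stop as soon as the weight exceeds $T/(w_0|\xi|^2)$. Let $\mathcal W$ be the set of words at which we stop. Replacing a word by all its one-letter extensions does not decrease the sum of the $(-1-\eta)$-th powers of the weights. This sum over $\mathcal W$ is therefore at least $1$, which gives $|\mathcal W|\gg T^{1+\eta}$.

Put $\mathcal S=\xi\mathcal W$. Each word in $\mathcal W$ has weight at most $T/|\xi|^2$, so $|v|^2\le T$ on $\mathcal S$. No word in $\mathcal W$ is a suffix of another. After cancelling their longest common suffix, two of them end in different letters, so they send $[\xi]$ to different points of $U$. The upper bound for $|\mathcal S|$ holds because $\cO^2$ is a lattice of rank four.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ensemble}]
Take $\mathcal S$ from Lemma \ref{thin} with $T=A^\sigma$, and put
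\[
\cZ^*=\{v\gamma g_0:\ v\in\mathcal S,\ \gamma\in\Delta[A/|v|^2]\}.
\]
By \eqref{pingpong}, different pairs $(v,\gamma)$ give different points, all in $U$. The vectors are congruent to $\xi g_0$ modulo $q$, and they satisfy $|z|^2\asymp A$ by \eqref{size}. Lemma \ref{count} gives
\[
|\cZ^*|\asymp\sum_{v\in\mathcal S}\frac A{|v|^2}\gg AT^\eta .
\]

We have $h(v\gamma g_0)=h'(v\gamma)$. Fix $v$ and $a$. By Lemma \ref{norm}, the number of $\gamma$ with $h'(v\gamma)=a$ is at most a constant times the number of elements of $\cO$ of norm $F_{h'}(a,h(v))$. This is a nonzero integer of size $O(A^2)$, so the count is $A^{o(1)}$ by the divisor bound. Hence $h$ takes each value at most $T^2A^{o(1)}\le A^{3\sigma}$ times on $\cZ^*$.

Next let $d\le A^{\kappa/8}$ be squarefree and coprime to $q$, and put $X=A/|v|^2\ge A^{1/2}$. By Lemmas \ref{local}(i) and \ref{count}, the number of $\gamma\in\Delta[X]$ with $h'(v\gamma)\equiv r\pmod d$ is
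\[
\ll X\prod_{p\mid d}\frac2{p-1}+d^3X^{1-\kappa}\ll\frac{3^{\omega(d)}}dX .
\]
Summing over $v$ proves (c) for $\cZ^*$. It follows that the mean of $\sum_{p\mid h(z),\,p\nmid q}1/p$ over $\cZ^*$ is
\[
\ll\sum_pp^{-2}+A^{-\kappa/8}\log A\ll1.
\]
Let $\cZ$ consist of those $z\in\cZ^*$ for which this sum is at most twice its mean. Then $|\cZ|\ge|\cZ^*|/2$, and (a), (b) and (c) hold.
\end{proof}

\section{First Moment Analysis}\label{first}

The aim of this section is the following bound.

\begin{proposition}\label{lower}
Uniformly in $a$, we have $|\mathcal R_a|\gg N\nu_a$. Consequently $\sum_nR(n)\gg N$.
\end{proposition}

Fix $a$, and write $k=k_a$ and $m=m_a$. We have $a\equiv a_*\pmod q$, and $q$ is a multiple of $a_*p$ for every prime $p\mid q$. So $a^\flat=|a/a_*|$ is an integer coprime to $q$, and $a^\flat\asymp A$.

Let $G$ be the ray class group of $K$ modulo $a^\flat$. We write $[\,\cdot\,]$ also for classes in $G$. By \eqref{bz}, the element $b_z$ is coprime to $a^\flat$ for $z\in\cZ_a$. Put
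\[
\cB=\{[b_z]:z\in\cZ_a\}\subset G,\qquad\text{so that }|\cB|\le m .
\]

\begin{lemma}\label{fibres}
The map $z\mapsto[b_z]$ on $\cZ_a$ has fibres of size $O(1)$.
\end{lemma}

\begin{proof}
The class $[b_z]$ determines $b_z$ modulo $a^\flat$ up to a unit, and hence modulo $a$ up to $O(1)$ possibilities. Suppose that $b_z\equiv b_{z'}\pmod a$. By adding a multiple of the first row of $M_{z'}$ to the second, we may arrange that $M_z\cdot h$ and $M_{z'}\cdot h$ have the same first row. They have the same determinant, so they are equal. Thus $\gamma=M_z^{-1}M_{z'}$ lies in $\Lambda$, and $z'=z\gamma$. Since $[z],[z']\in U$, we get $\gamma\in\Theta$.
\end{proof}

For $d\in\mathscr D_a$, define
\[
\mathcal M(d)=\max_{t\in G}\#\{\mathfrak d\subset\cO:\ \Nm\mathfrak d=d,\ [\mathfrak d]\in t\cB\}.
\]
Call $d$ \emph{good} if $\mathcal M(d)\le C_12^km/A$, where $C_1$ is a large constant.

\begin{lemma}\label{good}
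If $C_1$ is large enough, then
\[
\sum_{d\ \mathrm{good}}\frac{4^k}d\ge\frac{\Sigma^k}{2\,k!}.
\]
\end{lemma}

\begin{proof}
Choose $\fp_1,\dots,\fp_k$ independently among the prime ideals above $\mathscr P$, taking $\fp$ with probability $2/(\Sigma\Nm\fp)$. The norm of their product equals a given $d\in\mathscr D_a$ with probability $k!\,4^k/(\Sigma^kd)$. The probability that two of them have the same norm is $O(k^2/y_0)=o(1)$. When the norms are distinct, the ideals of norm $d$ are the $2^k$ ideals $\fp_1\cdots\fp_k\prod_{i\in I}\bar\fp_i\fp_i^{-1}$. So
\begin{equation}\label{Md}
\mathcal M(d)=\max_{t\in G}\#\{I:u_I\in t\cB\},\qquad u_i=[\bar\fp_i\fp_i^{-1}].
\end{equation}

Let $\widetilde G$ be the ray class group modulo $qa^\flat$, which has order $O(L^2)$. Since $4D_\Phi\mid q$, the function $\chi=\chi_E\circ\Nm$ is a nontrivial character of $\widetilde G$. The ideals above $\mathscr P$ are exactly the primes of degree one in $\ker\chi$ with norm in $(y_0,y_1]$. Apply Lemma \ref{SW} with $B=3/\sigma^2$ and sum by parts; the primes of degree two contribute $O(y_0^{-1/2})$. We find that $\fp_i$ lies in each class of $\ker\chi$ with probability $(1+O(1/L))/|\ker\chi|$.

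Let $J\le G$ be the image of $\ker\chi$ under the homomorphism $\mathfrak b\mapsto[\bar{\mathfrak b}\mathfrak b^{-1}]$. Then $(u_1,\dots,u_k)$ has density at most $(1+O(1/L))^k\le2$ with respect to the uniform distribution on $J^k$.

Every class in $(\cO/a^\flat\cO)^\times$ has a representative $\mu\equiv1\pmod q$, and then $[\bar\mu/\mu]\in J$. Since $a^\flat$ is coprime to $\operatorname{disc}(K)$, the kernel of $\mu\mapsto\bar\mu/\mu$ on $(\cO/a^\flat\cO)^\times$ is $(\Z/a^\flat\Z)^\times$. Therefore, by Proposition \ref{ensemble}(a),
\[
|J|\ge\frac{a^\flat}{|\cO^\times|}\prod_{p\mid a^\flat}\Big(1-\frac{\chi_K(p)}p\Big)\gg A .
\]
Also $\log|J|\ll\log A$. By Lemma \ref{subset} and \eqref{defk}, the maximum in \eqref{Md} has expectation
\[
\ll\frac{2^km}A+\log A\ll\frac{2^km}A .
\]
By Markov's inequality, the norm of $\fp_1\cdots\fp_k$ is a good element of $\mathscr D_a$ with probability at least $1/2$ when $C_1$ is large.
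\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Put $X=c_2N/A$, with $c_2>0$ so small that $|\Phi(z\gamma)|\le N$ for all $z\in\cZ_a$ and $\gamma\in\Delta[X]$. Let $\mathscr T$ be the set of pairs $(z,\gamma)\in\cZ_a\times\Delta[X]$ such that $\Phi(z\gamma)\in\cN_a(d)$ for some good $d$. We bound $|\mathscr T|$ from below, and then bound from above the number of pairs that give any one integer.

Fix $z\in\cZ_a$ and $d\in\mathscr D_a$. Sift the set of $\gamma\in\Delta[X]$ with $d\mid F(\Phi(z\gamma),a)$ by the primes $p\le y$, $p\nmid qd$. By Lemma \ref{count}, we may apply Lemma \ref{sieve} with
\[
\beta=\beta_z,\qquad Y=c_1X\beta_z(d),\qquad r_l\ll(dl)^3X^{1-\kappa}.
\]
Lemma \ref{local}(ii) gives $\beta_z(d)\asymp4^k/d$. The characters $\chi_K$, $\chi_E$ and $\chi_K\chi_E$ are nontrivial, so
\[
\sum_{p\le y}\frac{(1+\chi_K(p))(1+\chi_E(p))}p=\log L+O(1).
\]
The primes dividing $a$ change $V$ by a bounded factor, by Proposition \ref{ensemble}(a). Thus $V\gg1/L$. Since $d\le y$, we have $YV\gg X/(yL)$, while $\mathcal E\ll y^{4s+3}X^{1-\kappa}$ is negligible by the choice of $\theta$. Hence $\Phi(z\gamma)\in\cN_a(d)$ for $\gg X4^k/(dL)$ elements $\gamma\in\Delta[X]$. The sets $\cN_a(d)$ are disjoint, so Lemma \ref{good} gives
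\begin{equation}\label{Tlower}
|\mathscr T|\gg\frac{mX\Sigma^k}{k!\,L}\asymp\frac{2^km}{A}\,N\nu_a .
\end{equation}

Now let $n\in\cN_a(d)$ arise from a pair in $\mathscr T$. Then $n\equiv n_*\pmod q$, so $F(n,a)\equiv F_*\pmod q$. By the choice of $q$,
\[
|F(n,a)|=|F_*|\,d_1d_2,
\]
where $d_1$ has the same prime factors as $d$, and all prime factors of $d_2$ exceed $y$. As $F(n,a)\ll N^2$, the number $d_2$ has $O(1)$ prime factors. The primes dividing $a^\flat$ are less than $y_0$ and do not divide $q$. So $F(n,a)$ is coprime to $a^\flat$, and by \eqref{defF} so is $n$.

By Lemma \ref{norm}, each pair $(z,\gamma)$ that gives $n$ produces an ideal $(\alpha)$ of norm $F(n,a)$ in the class $[n][b_z]$. By Lemma \ref{fibres} and the last part of Lemma \ref{norm}, each ideal arises from $O(1)$ pairs. The number of pairs that give $n$ is therefore
\begin{equation}\label{mult}
\ll\#\{\mathfrak a\subset\cO:\ \Nm\mathfrak a=F(n,a),\ [\mathfrak a]\in[n]\cB\}.
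\end{equation}

Suppose first that $d_1\neq d$. Then $p^2\mid F(n,a)$ for some $p\in\mathscr P$. The roots of $F(\cdot,a)$ modulo $p$ are simple, so the number of such $n$ is
\[
\ll\sum_{p\in\mathscr P}\Big(\frac N{p^2}+1\Big)\ll\frac N{y_0}.
\]
For each of them, \eqref{mult} is at most the number of divisors of $F(n,a)$, which is $\ll L^k=\exp(O(\log^2L))$. These integers account for $O(N/\sqrt{y_0})$ pairs. This is negligible in \eqref{Tlower}, because $\nu_a\gg1/L$.

Suppose next that $d_1=d$. Factor $\mathfrak a=\mathfrak d\mathfrak e$ with $\Nm\mathfrak d=d$ and $\Nm\mathfrak e=|F_*|d_2$. There are $O(1)$ choices for $\mathfrak e$. For each of them $[\mathfrak d]\in[n][\mathfrak e]^{-1}\cB$, which leaves at most $\mathcal M(d)$ choices for $\mathfrak d$. Since $d$ is good, \eqref{mult} is $O(2^km/A)$.

Comparing with \eqref{Tlower} gives $|\mathcal R_a|\gg N\nu_a$. The second claim follows from \eqref{defR}, since $\sum_am_a=|\cZ|$.
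\end{proof}

\section{Second Moment Analysis}\label{second}

\begin{proposition}\label{upper}
We have $\sum_nR(n)^2\ll N$.
\end{proposition}

From here on we use only that $\mathcal R_a\subset\cN_a$. For $a\neq a'$, let $\Res(a,a')$ be the resultant of $F(\cdot,a)$ and $F(\cdot,a')$. These polynomials are irreducible and have the same leading coefficient, and they are distinct because $\rho_\Phi\neq0$. So
\begin{equation}\label{res}
0<|\Res(a,a')|\ll A^4=o(y_0).
\end{equation}
Put
\[
\mathfrak S(a,a')=\prod_{p\mid\Res(a,a'),\ p\nmid qaa'}\Big(1+\frac7p\Big).
\]

\begin{lemma}\label{pairs}
We have $|\cN_a|\ll N\nu_a$, and for $a\neq a'$,
\[
|\cN_a\cap\cN_{a'}|\ll N\nu_a\nu_{a'}\,\mathfrak S(a,a').
\]
\end{lemma}

\begin{proof}
Let $d\in\mathscr D_a$ and $d'\in\mathscr D_{a'}$. By \eqref{res}, the set $\cN_a(d)\cap\cN_{a'}(d')$ is empty unless $(d,d')=1$. In that case, the conditions $d\mid F(n,a)$ and $d'\mid F(n,a')$ place $n$ in one of $2^{k_a+k_{a'}}$ classes modulo $dd'$.

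Sift the integers $|n|\le N$ in these classes by the primes $p\le y$, $p\nmid qdd'$, removing the $\varrho(p)\le4$ roots of $F(n,a)F(n,a')$ modulo $p$. Lemma \ref{sieve} applies with
\[
\beta(p)=\frac{\varrho(p)}p,\qquad Y=\frac{2^{k_a+k_{a'}+1}N}{dd'},\qquad r_l\ll dd'l .
\]
If $p\nmid qaa'\Res(a,a')$, then $\varrho(p)=2(1+\chi_E(p))$. For the other primes we use $(1-4/p)^{-1}\le1+7/p$, which holds for $p\ge11$. The primes dividing $aa'dd'$ and not $q$ have a bounded sum of reciprocals. Hence $V\ll\mathfrak S(a,a')/L^2$. The error $\mathcal E\ll y^{2s+2}$ is smaller than $N/(y^2L^2)$, so
\[
|\cN_a(d)\cap\cN_{a'}(d')|\ll\frac N{L^2}\,\frac{2^{k_a}}d\,\frac{2^{k_{a'}}}{d'}\,\mathfrak S(a,a').
\]
Now sum over $d$ and $d'$, using
\[
\sum_{d\in\mathscr D_a}\frac{2^{k_a}}d\le\frac{(\Sigma/2)^{k_a}}{k_a!}=L\nu_a .
\]
The same sieve with the single polynomial $F(n,a)$ has $\varrho(p)=1+\chi_E(p)$ for $p\nmid qa$. It gives $|\cN_a(d)|\ll N2^{k_a}/(dL)$, and hence the first bound.
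\end{proof}

\begin{lemma}\label{singular}
We have $\sum_{a\neq a'}m_am_{a'}\mathfrak S(a,a')\ll|\cZ|^2$.
\end{lemma}

\begin{proof}
Expand $\mathfrak S(a,a')$ as the sum of $7^{\omega(d)}/d$ over the squarefree divisors $d$ of $\Res(a,a')$ that are coprime to $qaa'$. By \eqref{res} and the divisor bound, the terms with $d>A^{\kappa/8}$ contribute $O(1)$ to $\mathfrak S(a,a')$.

Fix $a$, and let $p\nmid qa$. The roots $\lambda_1,\lambda_2$ of $F(\cdot,1)$ in $\overline\F_p$ are nonzero, since $p\nmid\det\Phi$. If $p\mid\Res(a,a')$, then $\lambda_ia=\lambda_ja'$ for some $i,j$, which leaves at most three classes for $a'$ modulo $p$. By Proposition \ref{ensemble}(c), the terms with $d\le A^{\kappa/8}$ contribute
\[
\ll|\cZ|\sum_{d\text{ squarefree}}\frac{(7\cdot3\cdot3)^{\omega(d)}}{d^2}\ll|\cZ|
\]
to $\sum_{a'\neq a}m_{a'}\mathfrak S(a,a')$. Multiply by $m_a$ and sum over $a$.
\end{proof}

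\begin{proof}[Proof of Proposition \ref{upper}]
By \eqref{defR} and Lemma \ref{pairs},
\[
\sum_nR(n)^2\ll\frac N{|\cZ|^2}\sum_a\frac{m_a^2}{\nu_a}+\frac N{|\cZ|^2}\sum_{a\neq a'}m_am_{a'}\mathfrak S(a,a').
\]
The second term is $O(N)$ by Lemma \ref{singular}. By \eqref{stirling} and Proposition \ref{ensemble}(b), the first term is
\[
\ll\frac{NA}{|\cZ|}\,\Sigma^{3/2}e^{12\sigma^2\Sigma}\ll N\Sigma^{3/2}\exp\big((12\sigma-\eta\log2)\sigma\Sigma\big).
\]
This is $o(N)$, because $12\sigma=0.4\,\eta<\eta\log2$.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
By the Cauchy--Schwarz inequality and Propositions \ref{lower} and \ref{upper},
\[
\#\{n:R(n)>0\}\ge\frac{\big(\sum_nR(n)\big)^2}{\sum_nR(n)^2}\gg N .
\]
Every such $n$ lies in $[-N,N]$ and equals $\Phi(\xi\gamma)$ for some $\gamma\in\Gamma$.
\end{proof}

A subgroup of finite index in $\Gamma$ has the same limit set as $\Gamma$, so it inherits the hypotheses of Theorem \ref{main}. We use this in both remaining proofs.

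\begin{proof}[Proof of Theorem \ref{heights}]
A Kleinian group that preserves a circle has exponent at most $1$, so $\Gamma$ preserves no circle. Given $\gamma_0\in\Gamma$ and a modulus $r\ge1$, apply Theorem \ref{main} to $\Gamma(r)$, with $\Phi$ the identity matrix and $\xi$ the bottom row of $\gamma_0$. The values obtained are the heights $H(\gamma_0\gamma)$, $\gamma\in\Gamma(r)$, and they are all congruent to $H(\gamma_0)$ modulo $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{packings}]
Let $\Gamma<\SL_2(\C)$ be the lift of the orientation-preserving part of a geometrically finite group that has the limit set of the packing. The open discs of the packing are the components of the domain of discontinuity. By Ahlfors' finiteness theorem, their stabilizers are Fuchsian lattices. The limit set contains more than one circle, so $\Gamma$ preserves no circle. Thus $\Gamma$ is Zariski dense in the real group $\SL_2(\C)$, and it acts absolutely irreducibly on $\cV$.

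Identify $w\in\C$ with $[(w,1)]$, and put $\xi=(1,0)$. Write one disc of the packing as $\{\Phi<0\}$ with $\det\Phi=-1$. The discs in its orbit have curvatures $\Phi(\xi\gamma)$, $\gamma\in\Gamma$.

It remains to move $\Gamma$ into a Bianchi group, which we do as in the subarithmeticity theorem of \cite{KK}. Let $\mathcal L$ and $\mathcal L'$ be the $\Z$-spans of the orbits $\Gamma\cdot\Phi$ and $\Gamma\cdot\Pi_\xi$. Both span $\cV$ over $\mathbb R$, and they pair integrally because the curvatures are integers. Hence both are lattices.

The $\Gamma$-invariant quadratic forms on $\cV$ make up a line, which is defined over $\Q$ with respect to $\mathcal L$. Since $\det\Phi=-1$, the form $\det$ is rational on $\mathcal L\otimes\Q$. This space therefore contains the isotropic vector $\Pi_\xi$. So it is the orthogonal sum of a hyperbolic plane containing $\Pi_\xi$ and a negative definite plane. The latter is isometric to $(K,-t\Nm)$ for some imaginary quadratic field $K$ and some rational $t>0$.

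Consequently there is a linear map $\iota$ of $\cV$ with $\det\circ\,\iota=t^{-1}\det$ that carries $\mathcal L\otimes\Q$ onto $\cV(\Q)$ and $\Pi_\xi$ to a rational multiple of itself. After composing with $-1$ and with complex conjugation if necessary, we have $\iota(\Psi)=t^{-1/2}M\cdot\Psi$ for some $M\in\SL_2(\C)$.

The group $M\Gamma M^{-1}$ preserves the lattice $\iota\mathcal L\subset\cV(\Q)$. The image of $\SL_2(\cO)$ in $\operatorname{SO}(\cV)$ is an arithmetic group \cite[Theorem 4.1]{PR}, so it is commensurable with the stabilizer of $\iota\mathcal L$. Hence $\Gamma'=M\Gamma M^{-1}\cap\SL_2(\cO)$ has finite index in $M\Gamma M^{-1}$.

Let $\Phi'\in\cV(\Z)$ be a nonzero rational multiple of $\iota\Phi$. For some fixed $t'\in\Q^\times$, the numbers $t'\Phi'(\xi\gamma')$, $\gamma'\in\Gamma'$, are all curvatures of the packing. At most one disc has negative curvature, so Theorem \ref{main} applied to $\Gamma'$, $\Phi'$ and $\xi$ completes the proof.
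\end{proof}

\end{document}
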